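# Stanley's limit for Schubert polynomials exists and exceeds the layered constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U_n=\max_{w\in S_n}\mathfrak S_w(1,\dots,1)$. We prove Stanley's conjecture that $n^{-2}\log U_n$ converges. The limit is strictly larger than its analogue for layered permutations, contrary to a recent prediction. In base 2 it is less than $0.322$, which improves the previous bound of about $0.377$. We also prove that $n^{-2}\log B_n$ converges, where $B_n$ is the number of simple arrangements of $n$ pseudolines.

## 1. Introduction

Write $\Upsilon_w=\mathfrak S_w(1,\dots,1)$. This counts the reduced pipe dreams of $w$, and also its reduced bumpless pipe dreams. Logarithms are natural unless a base is shown.

### Previous results

Stanley [St] showed that $n^{-2}\log_2U_n$ lies asymptotically between $1/4$ and $1/2$. The existence of the limit is known as Stanley's conjecture [MPP, Conjecture 1.1]. It is listed as open in [APP] and, in November 2026, in [MMY, §7.2].

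Morales, Pak and Panova [MPP] solved the problem for *layered* permutations, which are direct sums of decreasing permutations. There the limit is $\gamma=0.20325\ldots$, or $0.29323\ldots$ in base 2. This was the best lower bound. The best upper bound, $\log_2(3\sqrt3/4)=0.377\ldots$, comes from alternating sign matrices; see [MPPY, §6] and [APP].

Merzon and Smirnov [MS] conjectured that all maximizers are layered. Anderson, Panova and Petrov [APP] found counterexamples at $n=17$, but predicted from simulations that the limit still equals $\gamma$.

The number $B_n$ counts commutation classes of reduced words for the longest element of $S_n$. Its growth has been studied since Knuth [Kn]. The best bounds are $0.2721\le n^{-2}\log_2B_n\le0.6496$ for large $n$ [CDFS, Da]. Both papers state the existence of the limit as open.

### New results

A *permuton* is a probability measure on $[0,1]^2$ with uniform marginals. Permutons form a compact space under the uniform distance $d$ between distribution functions. We identify a permutation with its rescaled permutation matrix. Every permuton is the limit of a sequence $w_n\in S_n$.

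Let $w\otimes1^K$ be obtained by replacing each 1 in the matrix of $w$ by a $K\times K$ identity matrix.

**Theorem A.**

1. There are $\varepsilon_n\to0$ such that $\log\Upsilon_{w\otimes1^K}\ge K^2(\log\Upsilon_w-\varepsilon_nn^2)$ for all $w\in S_n$ and $K\ge1$.
2. There is a continuous function $\Phi$ on permutons such that $n^{-2}\log\Upsilon_{w_n}\to\Phi(\mu)$ whenever $w_n\in S_n$ and $w_n\to\mu$.
3. The limit $\kappa=\lim n^{-2}\log U_n$ exists and equals $\max\Phi$.

Part 1 is an asymptotic form of the conjecture $\Upsilon_{w\otimes1^2}\ge\Upsilon_w^4$ of [MPP, §4].

**Theorem B.** We have $\gamma<\kappa\le e^{-3/2}$. In base 2,
$$0.29323\ldots<\lim n^{-2}\log_2U_n\le0.3219\ldots.$$
In particular, layered permutations miss the maximum by a factor $e^{\Omega(n^2)}$.

**Theorem C.** The limit $\lim n^{-2}\log B_n$ exists.

We do not determine the exact value of either limit.

### Method

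In a way that resembles the encoding of Yu [Yu], building on Lenart and Sottile [LS], we read a pipe dream as the Bruhat chain formed by its truncations. We record this chain by its rank functions. These obey a local rule that never amplifies errors. We can therefore assemble a large diagram from independent pieces of small ones, without matching the pipes along the seams. A comparison in Bruhat order shows that the result is almost reduced.

Rank functions of Demazure products are also used in [MPPY, De]. The decomposition into nearly affine pieces follows Cohn, Kenyon and Propp [CKP].

### Notation

We write $u\times v$ for the direct sum, $1^m$ for the identity of $S_m$, and $w_0(p)$ for the longest element of $S_p$. Put $\omega(x)=x\log(e/x)$ for $0<x\le1$, with $\omega(0)=0$ and $\omega(x)=1$ for $x>1$. We often use
$$\binom N{\le xN}:=\sum_{j\le xN}\binom Nj\le e^{N\omega(x)}.$$
Implied constants are absolute unless indicated.

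## 2. Pipe dreams as Bruhat chains

A *diagram* is a finite set $P$ of cells $(i,j)$ with $i,j\ge1$, in matrix coordinates. Cell $(i,j)$ carries the letter $i+j-1$. The *word* of $P$ reads the rows from top to bottom, each from right to left. Any order in which $(i,j)$ precedes $(i',j')$ whenever $i\le i'$ and $j\ge j'$ gives a commutation-equivalent word.

Label the left edge of row $i$ by $i$, and propagate labels upward and to the right as follows.

- A cell outside $P$, called an *elbow*, sends its left label to the top and its bottom label to the right.
- A cell of $P$ sends the larger incoming label to the top and the smaller to the right. It is *active* if the left label is the smaller, and *idle* otherwise.

Let $w(P)$ send $a$ to the column where label $a$ exits at the top. We recall some standard facts [BB, KM]. The permutation $w(P)$ is the Demazure product of the word of $P$. This word is reduced exactly when all cells of $P$ are active, and we then call $P$ *reduced*. The active cells of any $P$ form a reduced diagram $P^\circ$ with the same permutation. The length $\ell(w(P))$ is the largest size of a reduced subdiagram. If $\mathrm{PD}(w)$ is the set of reduced diagrams with permutation $w$, then
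$$\mathfrak S_w=\sum_{P\in\mathrm{PD}(w)}\prod_{(i,j)\in P}x_i .$$
For $w\in S_n$ these diagrams lie in the staircase $i+j\le n$.

The *defect* $\operatorname{def}P=|P|-\ell(w(P))$ is the number of idle cells. For a rectangle $R$, the diagram $P^\circ\cap R$ is reduced, since up to commutation its word is a factor of the word of $P^\circ$. So $R$ contains at least $\operatorname{def}(P\cap R)$ idle cells of $P$. For disjoint rectangles $R_s$ this gives
$$\sum_s\operatorname{def}(P\cap R_s)\le\operatorname{def}P.\tag{1}$$

Put $r_w(c,j)=\#\{a\le c:w(a)\le j\}$. Then $u\le v$ in Bruhat order if and only if $r_u\ge r_v$. Let $u_i$ be the permutation of the part of $P$ below row $i$. We encode the Bruhat chain $\cdots\le u_1\le u_0=w(P)$ by its *heights*
$$h_c(i,j)=r_{u_i}(c,i+j),\qquad i,j\ge0.$$
Regard the point $(i,j)$ as the southeast corner of cell $(i,j)$. Then $h_c(i,j)$ counts the edges with label at most $c$ on any down-right lattice path from $(0,0)$ to $(i,j)$. In particular $h_c$ increases by 0 or 1 at each step. At the four corners of a cell,
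$$h_c(\mathrm{NE})=\begin{cases}\max\{h_c(\mathrm{NW}),\,h_c(\mathrm{SE})-1\}&\text{for a cell of }P,\\ h_c(\mathrm{SW})&\text{for an elbow.}\end{cases}\tag{2}$$

Call a real function on the lattice points of a rectangle a *$P$-solution* if it satisfies (2) in every cell of the rectangle. Adding a constant preserves solutions. Induction over the cells gives the following.

**Lemma 1.** If two $P$-solutions differ by at most $D$ on the left and bottom sides of a rectangle, they differ by at most $D$ throughout it.

**Lemma 2.** Let $u,v\in S_M$ satisfy $|r_u-r_v|\le D$. Then
$$|\ell(u)-\ell(v)|\le2MD,\qquad|\log\Upsilon_u-\log\Upsilon_v|\le2M^2\omega(4D/M).$$

*Proof.* We may take $D$ to be an integer. Replacing a permutation $z$ by the longer of $z$ and $s_jz$ replaces $r(c,j)$ by $\max\{r(c,j-1),r(c,j+1)-1\}$.

Do this for $j=1,\dots,M-1$ in turn. For $j<M$ the new value is $\max\{r(c,j+1)-1,0\}$. Then do it for $j=M-1,\dots,1$. The combined effect of the two passes is
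$$r(c,j)\longmapsto\max\{r(c,j)-1,\ 0,\ c+j-M\}.$$

Apply $D$ such rounds to $v$. We obtain $z=yv$ with $\ell(z)=\ell(y)+\ell(v)$, $\ell(y)\le2MD$ and $r_z\le r_u$. Thus $u\le z$ and $\ell(u)\le\ell(v)+2MD$. Symmetry gives the first claim, and hence $\ell(z)-\ell(u)\le4MD$.

Macdonald's identity [Ma, (6.11)] states that $\ell(w)!\,\Upsilon_w=\sum a_1\cdots a_{\ell(w)}$, summed over the reduced words of $w$. Concatenating words for $y$ and $v$ gives $\Upsilon_v\le\Upsilon_y\Upsilon_v\le\binom{\ell(z)}{\ell(y)}\Upsilon_z$.

By the subword property, each member of $\mathrm{PD}(z)$ contains a member of $\mathrm{PD}(u)$. So $\Upsilon_z\le\binom{M^2}{\le4MD}\Upsilon_u$. Therefore $\Upsilon_v\le\binom{M^2}{\le4MD}^2\Upsilon_u$, and symmetry finishes the proof. ∎

## 3. Patchworks

Fix $\delta>0$ with $1/\delta$ an integer. Given $n$ and $L$, put $m=\lceil n/L\rceil$ and divide the square $[Lm]^2$ into $L^2$ *blocks* of side $m$. Let
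$$\mathcal C=\{\lfloor t\delta n\rfloor:t=0,1,\dots,4/\delta\}.$$
A block is *good* for a diagram if, for every $c\in\mathcal C$, the height $h_c$ is within $\delta m$ of an affine function on the boundary of the block. Otherwise it is *bad*.

**Lemma 3.** There is $L_0=L_0(\delta)$ such that, for all large $n$, every diagram admits an $L\in[2/\delta,L_0]$ with at most $\delta L^2$ bad blocks.

*Proof.* Otherwise there are $n_\nu\ge\nu$ and diagrams $P_\nu$ for which no $L\in[2/\delta,\nu]$ works. Interpolate their heights bilinearly. The maps $z\mapsto(h_c(n_\nu z)/n_\nu)_{c\in\mathcal C}$ are uniformly Lipschitz and vanish at 0. A subsequence converges locally uniformly to a Lipschitz map $f$.

By Rademacher's theorem, $f$ is differentiable at almost every $z$. For such $z$ and all large $L$, each coordinate of $f$ is within $\delta/(2L)$ of an affine function on the square of the $1/L$-grid containing $z$. By dominated convergence, for some $L\ge2/\delta$ this holds on all but $\delta L^2$ of the grid squares in $[0,1]^2$. Since $m/n_\nu\to1/L$, the corresponding blocks are good for large $\nu$ in the subsequence. This is a contradiction. ∎

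Let $n$ be large in terms of $\delta$, so that $Lm\le2n$ and $1/\delta\le m\le\delta n$. Let $\mathcal P$ be a nonempty family of reduced diagrams with permutations in $S_n$. For each member, choose $L$ by Lemma 3 and record:

- the value of $L$ and the labels on all block boundaries;
- the contents of the rightmost column of each block;
- the contents of the bad blocks.

The first item determines the permutation, the heights on block boundaries, and which blocks are bad. The first two items have $e^{o(n^2)}$ possible values. Given these, the third has at most $2^{4\delta n^2}$ values. So some subfamily $\mathcal P'$ with $|\mathcal P'|\ge e^{-4\delta n^2}|\mathcal P|$ has a common record. Let $w$ be its permutation.

A *filling* of a good block $B$ is a set $P\cap B$, with $P\in\mathcal P'$, whose rightmost column has been erased. Let $\mathcal F_B$ be the set of fillings. Members of $\mathcal P'$ differ only in their fillings, so
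$$\prod_{B\text{ good}}|\mathcal F_B|\ge|\mathcal P'|\ge e^{-4\delta n^2}|\mathcal P|.\tag{3}$$

Fix $P\in\mathcal P'$ and $K\ge1$. Let $P^K$ be obtained by replacing each cell of $P$ by a $K\times K$ square of cells. An edge labelled $a$ becomes $K$ edges labelled $K(a-1)+1,\dots,Ka$. Thus $P^K\in\mathrm{PD}(w\otimes1^K)$. Each block $B$ becomes a square $KB$ of side $Km$.

A *$K$-patchwork* is a diagram obtained from $P^K$ as follows. For every good $B$, divide $KB$ into $K^2$ *small squares* of side $m$. Replace the contents of each by a translate of an arbitrary member of $\mathcal F_B$.

**Proposition 4.** Every $K$-patchwork $Q$ has $w(Q)\in S_{4Kn}$, and
$$|r_{w(Q)}-r_{w\otimes1^K}|\le41\,\delta Kn,\qquad\operatorname{def}Q\le328\,\delta K^2n^2.$$

*Proof.* Put $N=KLm\le2Kn$. Since $Q\subseteq[N]^2$, we have $w(Q)\in S_{2N}$.

Fix $c\in\mathcal C$. Let $H$ and $G$ be the heights $h_{Kc}$ of $Q$ and of $P^K$. They agree on the left and bottom sides of $[0,N]^2$. We claim that if $|H-G|\le E$ on the left and bottom sides of $KB$, then $|H-G|\le E+10K\delta m$ on its whole boundary.

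For a bad block this is Lemma 1. For a good block, let $A$ be the affine function approximating $h_c$ on $\partial B$, and put $\tilde A(z)=KA(z/K)$. On $\partial(KB)$ we have $G(z)=Kh_c(z/K)$, with $h_c$ interpolated linearly along edges. So $|G-\tilde A|\le K\delta m$ there.

Every filling $F\in\mathcal F_B$ has an $F$-solution within $2\delta m$ of $A$ on $\partial B$. Indeed, take $h_c$ for the diagram that $F$ came from, and recompute it on the right side using the elbow rule. This changes values by at most $1\le\delta m$.

The functions $A$ and $\tilde A$ have the same gradient. After translating and adding a constant, each small square therefore carries a $Q$-solution within $2\delta m$ of $\tilde A$ on its boundary. By Lemma 1, the maximum of $|H-\tilde A|$ on that boundary exceeds its maximum on the left and bottom sides by at most $4\delta m$.

Induct over the $2K-1$ diagonals of small squares, starting in the southwest. The total increase is at most $8K\delta m$. Passing from $G$ to $\tilde A$ and back costs a further $2K\delta m$. This proves the claim.

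The same induction over the $2L-1$ diagonals of blocks gives $|H-G|\le40\delta Kn$ on the boundary of $[0,N]^2$. All cells outside this square are elbows. So the heights along its top and right sides are the ranks $r(Kc,j)$ for $0\le j\le2N$, and for larger $j$ the two ranks agree.

Every $c'\le4Kn$ is within $\delta Kn$ of some $Kc$. A difference of two rank functions changes by at most 1 when $c'$ changes by 1. This gives the first bound.

The number $|P\cap B|$ is the same for all members of $\mathcal P'$, because exchanging the contents of $B$ between two members gives another element of $\mathrm{PD}(w)$. Hence $|Q|\le K^2|P|=\ell(w\otimes1^K)$. Lemma 2 with $M=4Kn$ gives the second bound. ∎

## 4. Proof of Theorem A

Take $\mathcal P=\mathrm{PD}(w)$. By (3) there are at least $(e^{-4\delta n^2}\Upsilon_w)^{K^2}$ patchworks. Each is determined by $Q^\circ$ and its set of idle cells.

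By Proposition 4, the idle set has $e^{O(\omega(\delta))K^2n^2}$ possible values. The permutation $W=w(Q)$ has at most $(4Kn)!$ values. By Proposition 4 and Lemma 2, each of these satisfies $\Upsilon_W\le e^{O(\omega(\delta))K^2n^2}\Upsilon_{w\otimes1^K}$. So, for $n$ large in terms of $\delta$ alone,
$$K^2\log\Upsilon_w\le\log\Upsilon_{w\otimes1^K}+O(\omega(\delta))K^2n^2.$$
Since $\delta$ can be arbitrarily small, part 1 follows.

For $w\in S_n$ put $f(w)=n^{-2}\log\Upsilon_w$. Let $W\in S_N$ with $N\ge n$, and put $K=\lfloor N/n\rfloor$. Padded with fixed points, $w\otimes1^K\in S_N$ is at distance $O(1/n+n/N)$ from $w$. Part 1 and Lemma 2 give
$$f(W)\ge(Kn/N)^2\bigl(f(w)-\varepsilon_n\bigr)-2\omega\bigl(4d(w,W)+O(1/n+n/N)\bigr).$$

Let $w_k\to\mu$ and $W_l\to\mu$ be two sequences whose sizes tend to infinity. Letting $l\to\infty$ and then $k\to\infty$ gives $\liminf f(W_l)\ge\limsup f(w_k)$. So $f$ has a common limit $\Phi(\mu)$ along all such sequences. Lemma 2 gives $|\Phi(\mu)-\Phi(\mu')|\le2\omega(4d(\mu,\mu'))$. This proves part 2.

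Approximating a maximizer of $\Phi$ gives $\liminf n^{-2}\log U_n\ge\max\Phi$. Compactness, applied to the maximizing permutations, gives $\limsup n^{-2}\log U_n\le\max\Phi$. ∎

## 5. The upper bound

A *cylindric diagram* of period $m$ and height $T$ is a subset of $[T]\times\mathbb Z$ that is invariant under $(i,j)\mapsto(i,j+m)$ and contains no full row. Label its bottom edges by their column indices and propagate labels as before. This is well defined because every row has elbows. Let $Z_m(T)$ count the cylindric diagrams with no idle cell.

**Lemma 5.** There are numbers $t_m\le(2e^{-3/2}+o(1))m$ such that $\limsup_{T\to\infty}T^{-1}\log Z_m(T)\le t_m$.

*Proof.* Read letters modulo $m$. A row is then a cyclically decreasing element of the affine symmetric group $\tilde S_m$. So $Z_m(T)$ counts length-additive products of $T$ such elements.

Let $Z'_m(T)$ count those whose product is a minimal representative for $\tilde S_m/S_m$. By the subword property, any reduced word becomes a reduced word for such a representative after at most $m^2$ deletions. Hence $Z_m(T)\le(Tm+1)^{m^2}Z'_m(T)$.

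The $(m-1)$-Schur functions $\xi_v$ form a basis of $\mathbb Z[h_1,\dots,h_{m-1}]$ indexed by the minimal representatives. Here $h_r$ denotes the complete symmetric function, $\deg\xi_v=\ell(v)$, and $\xi_e=1$. We use three known facts.

- **Pieri rule** [LM, La]. For $r<m$ we have $h_r\xi_v=\sum\xi_{yv}$, over cyclically decreasing $y$ of length $r$ such that $yv$ is a minimal representative of length $r+\ell(v)$.
- **Rectangle property** [LM]. Each $\xi_v$ is a product of Schur functions of rectangles $a\times(m-a)$ and one of $(m-1)!$ fixed basis elements.
- **Bruhat chain formula** [LLMS]. The coefficient of $x_1\cdots x_{\ell(v)}$ in $\xi_v$ counts marked saturated Bruhat chains of minimal representatives from $e$ to $v$. In particular it is positive.

Let $t=t_m$ be the largest geometric mean of the hook lengths of a rectangle $a\times b$ with $a+b=m$. Consider the ring homomorphism given by $\phi(h_r)=t^r/r!$. On a function of degree $d$, it equals $t^d/d!$ times the coefficient of $x_1\cdots x_d$. So $\phi(\xi_v)>0$ for all $v$.

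The hook formula gives $\phi(s_{a\times b})=t^{ab}/\prod(\text{hooks})\ge1$ when $a+b=m$. By the rectangle property, there is $\zeta_m>0$ with $\phi(\xi_v)\ge\zeta_m$ for all $v$. The Pieri rule now gives
$$\zeta_mZ'_m(T)\le\phi(h_0+\dots+h_{m-1})^T\le e^{tT}.$$

It remains to estimate $t_m$. Let $X,Y$ be independent and uniform on $[0,1]$. The hook lengths are $i+j-1$ with $i\le a$ and $j\le b$. So the mean of $\log(\text{hook}/m)$ is at most
$$\mathbb E\log\frac{aX+bY+1}m\le\mathbb E\log\Bigl(\frac{X+Y}2+\frac1m\Bigr),$$
by concavity and symmetry in $X,Y$. The right side tends to $\log2-3/2$. ∎

*Proof that $\kappa\le e^{-3/2}$.* Apply Section 3 to $\mathcal P=\mathrm{PD}(w)$, where $\Upsilon_w=U_n$. Fix $J\ge1$. For a good block $B$, stack any $J$ fillings vertically and repeat the stack horizontally. This is a cylindric diagram of height $Jm$, since the last column of a filling is empty. Let $d_B$ be the largest number of idle cells per period among these diagrams. Deleting idle cells shows that
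$$|\mathcal F_B|^J\le Z_m(Jm)\binom{Jm^2}{\le d_B}.\tag{4}$$

Let $K$ be a large multiple of $J$. Form a patchwork by filling each good $KB$ with $K/J$ horizontal strips. Each strip consists of $K$ periods of a diagram attaining $d_B$.

In each row of a strip, the labels at a cell depend only on the labels entering that row from below at most $m$ columns to its left. So a strip, taken as a diagram by itself, has the same idle cells as the cylindric diagram outside its first $Jm$ periods. By (1) and Proposition 4,
$$\sum_B\frac KJ(K-Jm)\,d_B\le328\,\delta K^2n^2.$$
Letting $K\to\infty$ gives $\sum_Bd_B\le328\,\delta Jn^2$.

At most $\binom{L+1}2$ blocks meet the staircase, and the other good blocks have only the empty filling. Multiply (4) over the good blocks that meet the staircase. The binomial factors contribute at most $\binom{4Jn^2}{\le328\delta Jn^2}$. Take logarithms, divide by $J$, and let $J\to\infty$. With (3) and Lemma 5 this gives
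$$\log U_n\le\binom{L+1}2m\,t_m+O(\omega(\delta))n^2.$$
As $n\to\infty$ we have $m\to\infty$ and $Lm/n\to1$, while $L\ge2/\delta$. Thus $\kappa\le(1+\delta)e^{-3/2}+O(\omega(\delta))$. Let $\delta\to0$. ∎

## 6. Layered permutations are not asymptotically optimal

**Proposition 6.** For every $\beta>0$ there is $\varepsilon>0$ with the following property. Let
$$w=u\times w_0(p')\times w_0(p)\in S_n,\qquad u\in S_{m'},\qquad m',p',p\ge\beta n.$$
Put $m=m'+p'$, and let $\sigma$ exchange $m-k+i$ with $m+i$ for $1\le i\le k$. If $1/\varepsilon\le k\le\varepsilon n$, then
$$\Upsilon_{w\sigma}\ge2^{k^2}\Upsilon_w.$$

The first counterexample of [APP] has the form $w\sigma$ with $k=1$.

By [MPP], the layered maximum is attained by permutations whose last two layers have sizes $p\sim(1-\alpha)n$ and $p'\sim\alpha(1-\alpha)n$, where $\alpha=0.433\ldots$. Proposition 6 with $\beta=1/6$ and $k=\lfloor\varepsilon n\rfloor$ therefore gives $\kappa\ge\gamma+\varepsilon^2\log2$. This completes Theorem B.

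To prove the proposition, we show that it costs little to empty a small region between the two layers. We then insert the crossings of $\sigma$ there.

By [Wa, FK], $\mathfrak S_{1^m\times w_0(p)}$ is the generating function of *flagged tableaux*. These are semistandard tableaux $T$ of shape $\Delta_p=(p-1,\dots,1)$ whose entries in row $r$ are at most $m+r$. Setting $\pi_{r,c}=m+r-T_{r,c}$ identifies them with the set $\Pi(m,p)$ of plane partitions of shape $\Delta_p$ with entries in $[0,m]$.

**Lemma 7.** Let $M\le m$ and $k<p$. The following two sets have the same size:

- members of $\mathrm{PD}(1^m\times w_0(p))$ in which every letter below row $M$ exceeds $m+k$;
- flagged tableaux in which all entries of the first $k$ rows are at most $M$.

*Proof.* Let $F_z$ be the Stanley symmetric function. For $z\in S_p$, the members of $\mathrm{PD}(1^m\times z)$ lying in the first $M$ rows have generating function $F_z(x_1,\dots,x_M)$. Also, $F_z$ is the image of $\mathfrak S_z$ under the linear map $x^\alpha\mapsto s_\alpha$, where $s_\alpha$ is the Jacobi–Trudi determinant [Ma, Chapters IV and VII].

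Put $\nu=(p-1,\dots,p-k)$. For $z\in S_{p-k}$, let $\hat z=(p,\dots,p-k+1,z)$ in one-line notation. Then $\mathfrak S_{\hat z}=x^\nu\mathfrak S_z(x_{k+1},x_{k+2},\dots)$. Straightening the rows after the $k$th in the determinants shows that
$$F_z=\sum_\mu a_{z\mu}s_\mu\quad\Longrightarrow\quad F_{\hat z}=\sum_\mu a_{z\mu}s_{(\nu,\mu)}.$$

Let $b_z$ count the reduced diagrams below row $M$ with permutation $1^{m+k}\times z^{-1}w_0(p-k)$. Cutting after row $M$ shows that the first set has size $\sum_zb_zF_{\hat z}(1^M)$, where $1^M$ here means $M$ variables equal to 1. The same cut gives
$$\sum_zb_zF_z(x_1,\dots,x_M)=\mathfrak S_{1^{m+k}\times w_0(p-k)}(x_1,\dots,x_M,1,1,\dots)=\sum_\mu g_\mu s_\mu(x_1,\dots,x_M).$$
Here $g_\mu$ counts tableaux of shape $\Delta_{p-k}/\mu$ whose entries in row $r$ lie in $(M,m+k+r]$.

So $\sum_zb_za_{z\mu}=g_\mu$ whenever $\mu$ has at most $M$ rows. For all other $\mu$ we have $s_{(\nu,\mu)}(1^M)=0$. The first set therefore has size $\sum_\mu g_\mu s_{(\nu,\mu)}(1^M)$. This counts the second set according to the shape occupied by the entries at most $M$. ∎

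**Lemma 8.** For $\beta,\eta>0$ there is $\varepsilon>0$ such that the following holds whenever $\beta n\le m,p\le n$ and $t$ is an integer with $1/\varepsilon\le t\le\varepsilon n$. At least a fraction $e^{-\eta t^2}$ of $\Pi(m,p)$ has all entries in the first $t$ rows at least $t$. By transposition, the same holds for the first $t$ columns.

*Proof.* Choose $\theta\in(0,1/2)$ so small that $\binom{t^2+\lfloor5\theta t^2\rfloor}{t^2}\le e^{\eta t^2/2}$ for all $t$. Choose an integer $g$ with $g^\theta\ge e\cdot8^4$. We take $\varepsilon$ small in terms of these constants, $\beta$ and $\eta$. *Diagonal $s$* consists of the cells with $c-r=p-1-s$. It has $\lceil s/2\rceil$ cells when $s\le p-1$.

*Step 1: the law of a diagonal.* Let $a\le2t$ and $b=p-1-a$, so that $b\ge a$. Let $\lambda$ be the partition on diagonal $2a$.

Diagonals $1,\dots,2a$ form a symplectic Gelfand–Tsetlin pattern with top row $\lambda$. Extend $\pi$ by entries $m$ in rows $r\le0$. The diagonals from the opposite corner up to diagonal $2a$ then form a symplectic pattern of rank $b$ with top row $(m^{b-a},\lambda)$. Conversely, this top row forces all the added entries to equal $m$.

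Such patterns are counted by Weyl's dimension formula for the symplectic group [Pr]. In rank $a$ the count is proportional to $\prod_il_i\prod_{i<j}(l_i^2-l_j^2)$, where $l_i=\lambda_i+a+1-i$. For uniform $\pi$, the set $\{l_1>\dots>l_a\}\subseteq[m+a]$ therefore has probability proportional to
$$\prod_{i<j}(l_i^2-l_j^2)^2\prod_il_i^2\rho(l_i),\qquad\rho(y)=\prod_{s=m+a+1}^{m+b}\Bigl(1-\frac{y^2}{s^2}\Bigr).\tag{5}$$

*Step 2: few entries are small.* Call diagonal $2a$ *crowded* if more than $\theta t+1$ of its entries are below $t$. In that case $x=l_a<3t$, and there is a set $I$ of at least $\theta t$ indices $i<a$ with $l_i<3t$. Write
$$G(y)=y\prod_{i<a}(y^2-l_i^2)=R(y)\prod_{i\in I}(y^2-l_i^2).$$

The polynomial $R$ has degree at most $d=4t$. Interpolate it at the nodes $x+sg$ with $d<s\le2d+1$. The absolute values of the Lagrange coefficients at $x$ sum to at most
$$\sum_{i=0}^d\frac{(2d+1)!/(d+1)!}{i!\,(d-i)!}=\binom{2d+1}d2^d\le8^d.$$
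So some node $y$ has $|R(y)|\ge8^{-4t}|R(x)|$.

This node satisfies $4gt\le y\le12gt\le m/2$. For $i\in I$ we have $y^2-l_i^2\ge9gt^2\ge g|x^2-l_i^2|$. Hence
$$|G(y)|\ge g^{\theta t}8^{-4t}|G(x)|\ge e^t|G(x)|>0.$$
Also $\rho(x)\le1$, and $\rho(y)\ge\exp(-2py^2/m^2)\ge e^{-t}$ for small $\varepsilon$.

Replacing $x$ by $y$ thus multiplies the weight (5) by at least $e^t$. This map is at most $6t^2$-to-one: there are at most $2t$ choices for $y$ in the image and $3t$ choices for $x$. So diagonal $2a$ is crowded with probability at most $6t^2e^{-t}$. For large $t$, at least half of $\Pi(m,p)$ has no crowded diagonal $2a$ with $a\le2t$.

*Step 3: raising the small entries.* For such a $\pi$, raise to $t$ every entry below $t$ in the first $t$ rows. The result lies in $\Pi(m,p)$.

Diagonal $4t$ has $2t$ entries and is not crowded, so $\pi_{t,p-1-3t}\ge t$. All changed cells therefore lie on diagonals $s<4t$. By interlacing, each of these has at most $\theta t+2$ entries below $t$. So at most $5\theta t^2$ entries change.

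We can recover $\pi$ from its image and the multiset of pairs (row, old value) of the changed entries. There are $t^2$ possible pairs, so the fibres have size at most $e^{\eta t^2/2}$. The image has density at least $\frac12e^{-\eta t^2/2}\ge e^{-\eta t^2}$. ∎

*Proof of Proposition 6.* Put $M=m-7k$ and $t=8k$. We may assume $M\ge m'$. Choose $\eta>0$ with $3e^{-128\eta}\ge2$. Call $P\in\mathrm{PD}(w)$ *clear* if all its letters below row $M$ exceed $m+k$.

A member of $\mathrm{PD}(w)$ is a union of independently chosen pipe dreams for $u$, for $1^{m'}\times w_0(p')$, and for $1^m\times w_0(p)$. We consider them in turn.

- The first has no cell below row $M$.
- Choices of the second with no cell below row $M$ are counted by the $\pi\in\Pi(m',p')$ with $\pi_{r,c}\ge7k-(p'-r)$ everywhere. Since $c\le p'-r$, it suffices that the entries of the first $t$ columns are at least $t$.
- By Lemma 7, suitable choices of the third are counted by the $\pi\in\Pi(m,p)$ with $\pi_{r,c}\ge7k+r$ for $r\le k$. It suffices that the entries of the first $t$ rows are at least $t$.

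By Lemma 8, at least $e^{-128\eta k^2}\Upsilon_w$ diagrams are clear.

The permutation $\sigma$ is Grassmannian, with $\mathfrak S_\sigma=s_{k\times k}(x_1,\dots,x_m)$. So the number of $S\in\mathrm{PD}(\sigma)$ lying below row $M$ is
$$s_{k\times k}(1^{7k})=\prod_{i,j=1}^k\frac{7k+j-i}{i+j-1}\ge3^{k^2}.$$

The letters of such an $S$ are at most $m+k-1$. If $P$ is clear, then $S$ is disjoint from $P$, and its letters commute with all letters of $P$ below row $M$. The word of $P\cup S$ is thus equivalent to the word of $P$ followed by that of $S$.

Since $w$ preserves $[m]$, we have $\ell(w\sigma)=\ell(w)+k^2$. Hence $P\cup S\in\mathrm{PD}(w\sigma)$. The union determines both $P$ and $S$, so $\Upsilon_{w\sigma}\ge(3e^{-128\eta})^{k^2}\Upsilon_w$. ∎

## 7. Pseudoline arrangements

In this section "class" means commutation class. The class of a word is determined by its subwords in the pairs of letters $\{i,i+1\}$. Indeed, if these agree for two words, the first letter of one can be commuted to the front of the other.

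For a word of length at most $\Lambda$ on the alphabet $[M]$, write these subwords in binary and concatenate them with separators. The code has length at most $2\Lambda+M$, and deleting a letter deletes two binary symbols. So a given class arises, by deleting at most $D$ letters, from at most
$$4^D\binom{2\Lambda+M}{\le2D}\tag{6}$$
classes of such words.

View a reduced word as a wiring diagram. Its *heap* is the partial order on crossings generated by their order along each wire. Its *depth* is the size of a longest chain. To apply Section 3 we need depth $O(n)$, which we arrange by deleting a few crossings.

**Lemma 9.** For every integer $q\ge2$ there is an integer $C_q$ such that each reduced word in $S_n$ can be turned into a reduced word of depth at most $C_qn$ by deleting at most $3n^2/q$ letters.

*Proof.* Number the wires by their initial positions, from left to right. Give wire $a$ the colour $\lceil qa/n\rceil$. To *clean* a coloured word, delete all letters that swap equal colours. This does not change the sequence of colours at any time.

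After cleaning, every letter moves a smaller colour to the right past a larger one. Any word with this property is reduced, and its wires of equal colour never cross.

A *transfer* $c\to c\pm1$ recolours every $q^2$-th wire of colour $c$, counted from the left, with the colour $c\pm1$, and then cleans. It preserves the property above and deletes at most $n^2/q^2$ letters. Clean once, and then perform the transfers
$$q\to q-1,\ \dots,\ 2\to1,\quad1\to2,\ \dots,\ q-1\to q.$$
The first cleaning deletes at most $n^2/q$ letters, so at most $3n^2/q$ are deleted in all.

Fix a time in the original word and a position $x$. Let $g\in\mathbb Z^q$ count the colours in the first $x$ positions before the transfers, and let $g'$ count them afterwards. Put $\tau=q^{-2}$. A transfer moves $\lfloor\tau y\rfloor$ units out of a coordinate of current value $y$. So $g'=Ag+O_q(1)$ for a matrix $A$ depending only on $q$, with
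$$A_{1c}=(1-\tau)\tau^{c-1},\qquad A_{qc}=\tau^{c-1}\Bigl(\tau^{q-1}+(1-\tau)\sum_{j=2}^c\tau^{q+1-2j}\Bigr).$$
The ratios $\varrho_c=A_{qc}/A_{1c}$ are strictly increasing.

Let $X$ and $Y$ be the sets of wires in two initial segments of positions in the original word, with $X$ taken no later than $Y$. If $a\in X\setminus Y$ and $b\in Y\setminus X$, then $a$ moves to the right past $b$ between the two times, so $a<b$. Hence for some $c_0$, the vector $v=g(Y)-g(X)$ has $v_c\le0$ for $c<c_0$ and $v_c\ge0$ for $c>c_0$.

If a real vector with this sign pattern has $(Av)_1=(Av)_q=0$, then
$$\sum_cA_{1c}(\varrho_c-\varrho_{c_0})v_c=0.$$
All terms are nonnegative, so $v_c=0$ for $c\ne c_0$, and then $v=0$. By compactness, $\|v\|=O_q(|(Av)_1|+|(Av)_q|)$ for all vectors with such a sign pattern. It follows that only $O_q(1)$ of the vectors $g'$ share a given pair $(g'_1,g'_q)$.

To a surviving occurrence of the letter $x$, attach the vector $g'$ of the first $x$ positions just after it. Different crossings get different vectors, because $\sum_cg'_c=x$ and $\sum_cc\,g'_c$ increases at each occurrence of $x$.

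Just after the crossing, each of its two wires has exactly $g'_1$ wires of colour 1 strictly to its left. This number never increases along a wire. Likewise, the number of wires of colour $q$ strictly to the right never increases. So along a chain in the heap, $g'_1$ weakly decreases and $g'_q$ weakly increases. The pair takes at most $2n+1$ values, each $O_q(1)$ times. ∎

*Proof of Theorem C.* Fix $q$, and put $T=C_qn$ and $n'=n+T$. By Lemma 9 and (6), there are at least $B_ne^{-O(\omega(1/q))n^2}$ classes of reduced words in $S_n$ of depth at most $T$.

Each is a product of $T$ possibly empty factors, each consisting of distinct commuting letters. Add $T$ to every letter and place the $i$th factor in row $i$. This gives a family $\mathcal P$ of reduced diagrams with permutations in $S_{n'}$. Their words are pairwise inequivalent and use only letters strictly between $T$ and $T+n$.

Fix $\delta$, take $n$ large, and apply Section 3 to $\mathcal P$ with $n'$ in place of $n$. For each good $B$, choose $\mathcal F'_B\subseteq\mathcal F_B$ containing one filling from each class that occurs. A diagram can be read block by block, starting each block with its rightmost column. So the class of a member of $\mathcal P'$ is determined by the classes of its fillings, and $\prod_B|\mathcal F'_B|\ge|\mathcal P'|$.

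Consider the $K$-patchworks $Q$ that use only the sets $\mathcal F'_B$. There are at least $|\mathcal P'|^{K^2}$ of them. Read $Q$ in a fixed admissible order in which each small square and each bad $KB$ is a factor.

Suppose we know the class of $Q$ and the number of occurrences of each letter in each small square. We can then split each subword in $\{i,i+1\}$ among the factors. This recovers the class of each small square, and hence $Q$. The letter counts have at most $(m+1)^{2mK^2L^2}=e^{K^2o(n^2)}$ values, as $n\to\infty$ with $q$ and $\delta$ fixed.

By Proposition 4 and (6), the reduced diagrams $Q^\circ$ therefore represent at least $e^{K^2E}$ classes, where
$$E=\log B_n-O(\omega(1/q))\,n^2-O(\omega(\delta))\,n'^2.$$

Every cell of $Q$ lies in $KB$ for a block $B$ that meets a member of $\mathcal P$. So all letters lie in a fixed interval of fewer than $N=K(n+4m)$ integers. After a shift, our classes are classes of reduced words in $S_N$.

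Each permutation in $S_N$ has at most $B_N$ classes, since appending a fixed word that completes it to $w_0(N)$ is injective on classes. The same argument shows that $B_N$ is nondecreasing. Hence $N!\,B_N\ge e^{K^2E}$. Letting $K\to\infty$ and using $m\le\delta n'$, we obtain
$$\liminf_{N\to\infty}\frac{\log B_N}{N^2}\ge\frac{\log B_n-O(\omega(1/q))\,n^2-O(\omega(\delta))\,n'^2}{(n+4\delta n')^2}.$$
Recall that $n'=(1+C_q)n$. Take the upper limit as $n\to\infty$, then let $\delta\to0$, and finally let $q\to\infty$. The right side tends to $\limsup n^{-2}\log B_n$. ∎
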